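\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\AGL}{\operatorname{AGL}}
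\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Prob}{\operatorname{Prob}}

\begin{document}

\title[Non-unique prime factorizations for measure equivalence]{Non-unique prime factorizations for measure equivalence of countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the factorization of a countable group into prime direct factors is not unique up to measure equivalence, and that not even the number of factors is an invariant. In fact, every nonempty finite set of integers greater than one is the set of lengths of the prime factorizations of some linear group with property (T). The examples are $S$-arithmetic affine groups, for which we determine all direct product decompositions up to measure equivalence.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Two countable groups $\Gamma$ and $\Lambda$ are \textit{measure equivalent}, written $\Gamma\sim\Lambda$, if they admit commuting free measure preserving actions on a standard $\sigma$-finite measure space, each with a fundamental domain of finite measure \cite{Gr93}. Any two lattices in the same locally compact second countable group are measure equivalent. The relation $\sim$ is compatible with direct products, so the measure equivalence classes of infinite groups form a commutative semigroup. This paper is about factorization in that semigroup.

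\begin{definition}
An infinite countable group is \textit{prime} if it is not measure equivalent to a direct product of two infinite countable groups. A \textit{prime factorization} of $\Gamma$ of \textit{length} $r$ is a measure equivalence $\Gamma\sim\Lambda_1\times\dots\times\Lambda_r$ in which every $\Lambda_i$ is prime. Two prime factorizations are \textit{equivalent} if they have the same length and, after reordering, their factors are measure equivalent.
\end{definition}

Unique prime factorization for measure equivalence was discovered by Monod and Shalom \cite[Theorem~1.16]{MS06}. They showed that if a product of $r$ torsion-free groups in their class $\mathcal C_{\rm reg}$ is measure equivalent to a product of $s$ infinite torsion-free groups, then $s\leq r$, and that the factors can be matched when $s=r$. Sako obtained a similar theorem for non-amenable bi-exact groups \cite{Sa09}, and further uniqueness results were proved in \cite{DHI16,Dr22}. More recently, Ding and Drimbe classified the decompositions of a product of non-amenable bi-exact groups into two i.c.c.\ factors \cite{DD25}. Infinite direct sums are treated in \cite{DD25,ITD25}.

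Each of these theorems puts a hypothesis on the factors, usually some form of negative curvature. They leave open the general question: \textit{are any two prime factorizations of a countable group equivalent, or at least of the same length?} To our knowledge, no example of non-uniqueness was known. We answer both parts of the question negatively. Throughout the paper, we fix an integer $n\geq 4$.

\begin{mthm}\label{mthm:example}
For a squarefree integer $m\geq 1$, let $\Gamma_m=\Z[1/m]^n\rtimes\SL_n(\Z[1/m])$. The groups $\Gamma_m$ are prime and pairwise not measure equivalent, while
\[
\Gamma_m\times\Gamma_{m'}\sim\Gamma_{\gcd(m,m')}\times\Gamma_{\operatorname{lcm}(m,m')}.
\]
In particular, $\Gamma_2\times\Gamma_3\sim\Gamma_1\times\Gamma_6$, and these two prime factorizations have no factor in common.
\end{mthm}

Our second result shows that the lengths can be prescribed at will.

\begin{mthm}\label{mthm:lengths}
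Let $L\subset\{2,3,\dots\}$ be finite and nonempty. There is a linear group $\Gamma$ with property (T) which has a prime factorization of length $r$ if and only if $r\in L$.
\end{mthm}

\begin{remark}
The measure equivalence in Theorem~\ref{mthm:example} is elementary: both sides are lattices in the same locally compact group. The content lies in primeness, and here the translations are essential. The groups $\SL_n(\Z[1/m])$ satisfy the same relations, but $\SL_n(\Z[1/p])$ is not prime, because both $\SL_n(\R)$ and $\SL_n(\Q_p)$ contain lattices. In the affine case, the $p$-adic factors are still remembered by the measure equivalence class. However, they can only be split off as countable groups together with enough archimedean factors, and there may be several ways to distribute the latter.
\end{remark}

Both theorems follow from a description of all product decompositions of a family of lattices.

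\begin{notation}\label{not:rings}
By a \textit{local field} we mean $\R$, $\C$, or a finite extension of some $\Q_p$. Let $\cK$ be the class of topological rings $k=\prod_{v}k_v$ which are nonempty finite products of local fields. For $\ell$ a prime or $\infty$, let $k_\ell$ be the product of those $k_v$ which are finite extensions of $\Q_\ell$, where $\Q_\infty=\R$. Put $d_\ell(k)=\dim_{\Q_\ell}k_\ell$, and
\[
G(k)=k^n\rtimes\SL_n(k)=\prod_v G(k_v).
\]
We call $k\in\cK$ \textit{balanced} if $d_p(k)\leq d_\infty(k)$ for every prime $p$. A balanced ring is \textit{minimal} if it is not a product of two balanced rings.
\end{notation}

Note that a balanced ring has at least one archimedean factor. Measure equivalence of locally compact groups is recalled in Section~\ref{ssec:couplings}.

\begin{mthm}\label{mthm:decomp}
Let $k,k'\in\cK$.
\begin{enumerate}[nolistsep]
\item $G(k)$ contains a lattice if and only if $k$ is balanced.
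\item $G(k)\sim G(k')$ if and only if $k\cong k'$.
\item Let $\Gamma<G(k)$ be a lattice and let $\Lambda_1,\dots,\Lambda_r$ be infinite countable groups. Then $\Gamma\sim\Lambda_1\times\dots\times\Lambda_r$ if and only if $k\cong k^{(1)}\times\dots\times k^{(r)}$ for balanced rings $k^{(i)}$ with $\Lambda_i\sim G(k^{(i)})$.
\end{enumerate}
Consequently, a lattice $\Gamma<G(k)$ is prime if and only if $k$ is minimal. The equivalence classes of prime factorizations of $\Gamma$ correspond bijectively to the factorizations of $k$ into minimal balanced rings, taken up to order and isomorphism.
\end{mthm}

Here is a concrete instance of factorizations of different lengths.

\begin{corollary}
Let $K$ be a totally real number field of degree $d$ in which $2$ and $3$ are inert, such as $\Q(\sqrt5)$. Let $\cO$ be its ring of integers, and put $\Gamma_{K,m}=\cO[1/m]^n\rtimes\SL_n(\cO[1/m])$. Then
\[
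\Gamma_{K,2}\times\Gamma_{K,3}\sim\Gamma_{K,6}\times\underbrace{\Gamma_1\times\dots\times\Gamma_1}_{d}
\]
is a measure equivalence between a product of $2$ prime groups and a product of $d+1$ prime groups.
\end{corollary}
\begin{proof}
The groups $\Gamma_{K,2}$, $\Gamma_{K,3}$, $\Gamma_{K,6}$ and $\Gamma_1$ are lattices in $G(k)$ for $k$ equal to $\R^d\times K_2$, $\R^d\times K_3$, $\R^d\times K_2\times K_3$ and $\R$, respectively. These rings are minimal, since the fields $K_2$ and $K_3$ have degree $d$. Both products are lattices in $G(\R^{2d}\times K_2\times K_3)$.
\end{proof}

The proof of Theorem~\ref{mthm:decomp} has three parts. We first show that measure equivalence cocycles between the groups $G(k)$ untwist (Proposition~\ref{prop:cocycle}). The linear part of such a cocycle is handled by Zimmer's superrigidity theorem, in the form given by Fisher and Margulis \cite{Zi84,FM03}. For connected Lie groups, Witte \cite{Wi96} showed how superrigidity extends from a Levi subgroup to the whole group. In our setting $p$-adic fields occur, and the translation part of the cocycle has to be controlled on the Levi subgroup with no integrability assumption. We do this using a property (T) subgroup which commutes with a contracting element. Next, the method of Furman \cite{Fu99}, as developed in \cite{BFS13}, shows that every countable group measure equivalent to a lattice in $G(k)$ is virtually such a lattice itself (Theorem~\ref{thm:rigidity}). Finally, we decide which $G(k)$ contain lattices. Theorem~\ref{mthm:lengths} uses in addition a theorem of Kainrath on zero-sum sequences \cite{Ka99}.

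\begin{remark}
The factors in this paper are always countable groups. We make no claim about uniqueness of prime factorizations of equivalence relations or of II$_1$ factors.
\end{remark}

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} contains background on couplings, cocycles and the groups $G(k)$. The rigidity results are proved in Section~\ref{sec:rigidity}. In Section~\ref{sec:products} we study lattices in $G(k)$ and deduce Theorems~\ref{mthm:example}, \ref{mthm:lengths} and \ref{mthm:decomp}.

\section{Preliminaries}\label{sec:prelim}

All locally compact groups are second countable, and ``p.m.p.'' stands for probability measure preserving. Identities involving measurable maps hold almost everywhere, for each choice of the group elements in them.

\subsection{Couplings and cocycles}\label{ssec:couplings}
We follow \cite[Section~1.2 and Appendix~A]{BFS13}. Let $G$ and $G'$ be unimodular locally compact groups. A \textit{$(G,G')$-coupling} is a standard measure space $(\Omega,m)$ with a measure preserving action of $G\times G'$, such that $\Omega\cong G\times Y$ as a $G$-space and $\Omega\cong G'\times X$ as a $G'$-space. Here the groups carry Haar measure, and $X$ and $Y$ are finite measure spaces. We write $G\sim G'$ if a coupling exists. This is an equivalence relation, and a lattice is measure equivalent to its ambient group. Almost every ergodic component of a coupling is a coupling.

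A coupling induces finite measure preserving actions $G\curvearrowright X$ and $G'\curvearrowright Y$, which are ergodic if the coupling is. On $G'\times X$, the action of $G$ has the form
\begin{equation}\label{eq:coupling}
g(h,x)=(h\,\alpha(g,x)^{-1},gx)
\end{equation}
for a cocycle $\alpha:G\times X\to G'$.

If $\alpha:G\times X\to G'$ is any cocycle and $Z$ is a Borel $G'$-space, a map $f:X\to Z$ is \textit{$\alpha$-equivariant} if $f(gx)=\alpha(g,x)f(x)$.

\begin{definition}
A cocycle $\alpha:G\times X\to G'$ over a p.m.p.\ action is \textit{cofinite} if every standard Borel $G'$-space $Z$ which admits an $\alpha$-equivariant map $X\to\Prob(Z)$ carries a $G'$-invariant probability measure.
\end{definition}

The cocycle of a coupling is cofinite. Indeed, if $f:X\to\Prob(Z)$ is $\alpha$-equivariant, then $(h,x)\mapsto hf(x)$ is $G$-invariant. It therefore defines a $G'$-equivariant map $Y\to\Prob(Z)$, whose average is an invariant measure.

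Cofiniteness is clearly preserved when $\alpha$ is replaced by a cohomologous cocycle, or composed with a continuous surjective homomorphism. It is also preserved by pulling back to a finite extension $X'\to X$, as one sees by averaging over the fibers.

\subsection{Cocycles into amenable and algebraic groups}
We use the following two theorems. The \textit{algebraic hull} of a cocycle over an ergodic action, with values in an algebraic group over a local field, is the smallest algebraic subgroup into which it is cohomologous. It is unique up to conjugacy, it becomes connected over a suitable finite ergodic extension, and it passes to algebraic quotients. See \cite[Section~9.2]{Zi84} and \cite[Section~3]{FM03}.

\begin{theorem}[{\cite[Theorem~9.1.1]{Zi84}}]\label{thm:T}
A cocycle over an ergodic p.m.p.\ action of a locally compact group with property (T), with values in an amenable locally compact group, is cohomologous to a cocycle with values in a compact subgroup.
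\end{theorem}

\begin{theorem}[{\cite[Section~3.3]{FM03}}]\label{thm:super}
Let $k\in\cK$, and let $H=\SL_n(k)\curvearrowright X$ be an ergodic p.m.p.\ action. Let $\mathbf M$ be a connected adjoint semisimple group over a local field $F$. Every cocycle $H\times X\to\mathbf M(F)$ with algebraic hull $\mathbf M$ is cohomologous to one of the form $\pi_0(h)c_0(h,x)$. Here $\pi_0:H\to\mathbf M(F)$ is a continuous homomorphism, and $c_0$ takes values in a compact subgroup centralizing $\pi_0(H)$.
\end{theorem}

Because the hull is semisimple, Theorem~\ref{thm:super} needs no integrability hypothesis. We also recall the form of the homomorphisms $\pi_0$ (see \cite[Section~I.2.6]{Ma91}). If $F$ is a finite extension of $\Q_\ell$, then $\pi_0$ factors through $\SL_n(k_\ell)$ and is rational over $\Q_\ell$. Over $\bar F$, the $\Q_\ell$-group $\SL_n(k_\ell)$ becomes a product of copies of $\SL_n$, indexed by the $\Q_\ell$-algebra homomorphisms $k_\ell\to\bar F$. This has two consequences for a nontrivial $\pi_0$.
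\begin{enumerate}[label=(\alph*),nolistsep]
\item $\dim\mathbf M\geq n^2-1$.
\item If $\mathbf M=\PGL_n$, then exactly one copy of $\SL_n$ has nontrivial image, and so it is defined over $F$. Thus $\pi_0$ is conjugate under $\PGL_n(F)$ to the projectivization of
\begin{equation}\label{eq:pi}
\pi(h)=\iota(h)\qquad\text{or}\qquad\pi(h)={}^t\iota(h)^{-1},
\end{equation}
where $\iota:k\to F$ is a continuous unital ring homomorphism, applied entrywise.
\end{enumerate}

\subsection{The affine groups}\label{ssec:affine}
Fix $k\in\cK$, and write $G=G(k)$, $V=k^n$ and $H=\SL_n(k)$. We denote by $e_1,\dots,e_n$ the standard basis of $V$, by $E_{ij}$ the matrix units, and by $T<H$ the diagonal subgroup. Let $H_i\cong\SL_{n-1}(k)$ be the subgroup of $H$ which fixes $e_i$ and preserves the span of the other basis vectors. The groups $G$, $H$ and $H_i$ are unimodular. Since $n\geq4$, they have property (T) \cite[Section~1.4]{BHV08}.

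Let $\AGL_n(k)=k^n\rtimes\GL_n(k)$ and $\hat G=\AGL_n(k)\rtimes\Aut(k)$, where $\Aut(k)$ is the finite group of continuous automorphisms of $k$. We view $\hat G$ as the group of semilinear affine bijections of $V$. It contains $G$ as a normal subgroup, and $\hat G/G\cong k^\times\rtimes\Aut(k)$ is virtually abelian.

\begin{lemma}\label{lem:Mautner}
In a unitary representation of $G$, every $H_i$-invariant vector is $G$-invariant. In particular, $H_i$ and $H$ are ergodic in every ergodic p.m.p.\ action of $G$.
\end{lemma}
\begin{proof}
By the Howe--Moore theorem for each $\SL_n(k_v)$, the vector is $H$-invariant. The $H$-conjugacy class of every $u\in V$ has the identity in its closure, so the vector is also $V$-invariant.
\end{proof}

The next lemma is Furstenberg's well-known argument for the Borel density theorem.

\begin{lemma}\label{lem:unip}
Let $F$ be a local field, $F_0\subset F$ a closed subfield, and $N$ a nilpotent endomorphism of a finite-dimensional $F$-vector space $W$. A probability measure on $\bP(W)$ which is invariant under $\exp(tN)$ for all $t\in F_0$ is concentrated on $\bP(\ker N)$.
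\end{lemma}
\begin{proof}
As $t\to\infty$ in $F_0$, the point $\exp(tN)[w]$ converges to $[N^jw]\in\bP(\ker N)$, where $j$ is maximal with $N^jw\neq0$. The measure equals its image under this limit map.
\end{proof}

\begin{lemma}\label{lem:density}
\begin{enumerate}[nolistsep]
\item The only probability measure on $\hat G$ which is invariant under conjugation by $G$ is the Dirac mass at the identity.
\item If $\Delta<G$ is a lattice, then for every $\ell$ its projection to $G(k_\ell)$ is Zariski dense over $\Q_\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $G(k_\ell)$ is generated by the finitely many unipotent one-parameter subgroups $t\mapsto tse_j$ and $t\mapsto 1+tsE_{ij}$. Here $t\in\Q_\ell$, $i\neq j$, and $s$ runs over a $\Q_\ell$-basis of $k_\ell$.

(1) The group $\hat G$ acts on each $k_\ell^n$ by $\Q_\ell$-affine maps, so it embeds into $\prod_\ell\GL(k_\ell^n\oplus\Q_\ell)$. Apply Lemma~\ref{lem:unip} to the conjugation action of the above subgroups on the corresponding matrix algebras. It shows that the measure is concentrated on the centralizer of $G$. An affine map commuting with all translations is a translation, and a translation commuting with $H$ is trivial.

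(2) By Chevalley's theorem, the Zariski closure is the stabilizer of a line in a rational representation. The orbit of this line carries an invariant probability measure, coming from $G/\Delta$. By Lemma~\ref{lem:unip}, almost every point of the orbit is fixed by $G(k_\ell)$. So the orbit is a single point.
\end{proof}

\section{Measure equivalence rigidity of affine groups}\label{sec:rigidity}

We keep the notation of Section~\ref{ssec:affine}. We start with the linear part of a cocycle, restricted to $H$. For a local field $F$, let $\mu_n(F)$ be the group of $n$-th roots of unity in $F$.

\begin{lemma}\label{lem:linear}
Let $H\curvearrowright X$ be an ergodic p.m.p.\ action, $F$ a local field, and $A:H\times X\to\SL_n(F)$ a cocycle. Suppose there is no $A$-equivariant map $X\to\Prob(\SL_n(F))$, where $\SL_n(F)$ acts on itself by left translation. Then there are a measurable map $\phi:X\to\GL_n(F)$ with constant determinant and a homomorphism $\pi$ as in \eqref{eq:pi} such that
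\[
\phi(hx)^{-1}A(h,x)\phi(x)\in\mu_n(F)\,\pi(h).
\]
\end{lemma}
\begin{proof}
Let $\mathbf L\leq\SL_n$ be the algebraic hull of $A$, and let $X'\to X$ be a finite ergodic extension over which the hull is $\mathbf L^0$. Over $X'$ we may assume that $A$ takes values in $\mathbf L^0(F)$. Let $\mathbf N$ be the largest solvable normal subgroup of $\mathbf L^0$, so that $\mathbf M=\mathbf L^0/\mathbf N$ is adjoint semisimple. By Theorem~\ref{thm:super}, the image of $A$ in $\mathbf M(F)$ is cohomologous to a cocycle $\pi_0c_0$.

Suppose that $\pi_0$ is trivial. Then there is an $A$-equivariant map $X'\to\mathbf M(F)/C$ for some compact subgroup $C$. The image of $\mathbf L^0(F)$ in $\mathbf M(F)$ is open of finite index, so by ergodicity this map takes values in a single $\mathbf L^0(F)$-orbit. The stabilizers are extensions of compact groups by $\mathbf N(F)$, hence amenable. By Theorem~\ref{thm:T}, the cocycle $A$ is cohomologous over $X'$ into a compact subgroup of $\SL_n(F)$. This gives an equivariant map $X'\to\Prob(\SL_n(F))$. Averaging it over the fibers of $X'\to X$ contradicts the hypothesis.

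So $\pi_0$ is nontrivial, and $\dim\mathbf M\geq n^2-1$. It follows that $\mathbf L=\SL_n$ and $\mathbf M=\PGL_n$, and we can take $X'=X$. Now $\pi_0$ is conjugate to the projectivization of some $\pi$ as in \eqref{eq:pi}. Its image has trivial centralizer, so $c_0$ is trivial. We obtain $\bar\phi:X\to\PGL_n(F)$ such that $\bar\phi(hx)^{-1}A(h,x)\bar\phi(x)=\pi(h)$ in $\PGL_n(F)$. The map $\det\bar\phi:X\to F^\times/(F^\times)^n$ is $H$-invariant, hence constant. Any measurable lift $\phi$ of $\bar\phi$ with constant determinant has the required property.
\end{proof}

\begin{proposition}\label{prop:cocycle}
Let $G\curvearrowright X$ be an ergodic p.m.p.\ action, $F$ a local field, and $\alpha:G\times X\to G(F)$ a cofinite cocycle. Then there are a continuous surjective ring homomorphism $\iota:k\to F$ and a measurable map $\phi:X\to\AGL_n(F)$ such that
\begin{equation}\label{eq:untwist}
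\alpha(g,x)=\phi(gx)\,\iota(g)\,\phi(x)^{-1}.
\end{equation}
\end{proposition}
\begin{proof}
Write $\alpha(g,x)$ as the affine map $w\mapsto A(g,x)w+b(g,x)$. We will conjugate $\alpha$ several times by maps $X\to\AGL_n(F)$ whose linear part has constant determinant. Such a conjugation is a passage to a cohomologous cocycle followed by an automorphism of $G(F)$, so it preserves cofiniteness.

\textbf{Step 1: the linear part on $H$.}
By Lemma~\ref{lem:Mautner}, $H$ is ergodic on $X$. Suppose there is a map $X\to\Prob(\SL_n(F))$ which is equivariant for $A|_{H\times X}$. After convolving on the right with a fixed probability density, we may assume that its values have densities $f_x$. Then $(\sqrt{f_x})_x$ is an $H$-invariant vector in the unitary representation of $G$ on $L^2(X;L^2(\SL_n(F)))$ defined by $A$. By Lemma~\ref{lem:Mautner} it is $G$-invariant. Cofiniteness then gives a translation invariant probability measure on $\SL_n(F)$, which is absurd.

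So Lemma~\ref{lem:linear} applies. We may assume that $A(h,x)\in\mu_n(F)\pi(h)$ for $h\in H$, with $\pi$ and $\iota$ as in \eqref{eq:pi}. We extend $\pi$ to $G$ by making it trivial on $V$.

\textbf{Step 2: the linear part on $V$.}
Let $u=se_l$ with $s\in k$. For $i\neq j$, $j\neq l$ and $t\in k$, the element $h=1+tE_{ij}$ commutes with $u$. The cocycle identity gives
\[
[A(u,hx)]=[\pi(h)A(u,x)\pi(h)^{-1}]\quad\text{in }\bP(M_n(F)).
\]
Apply Lemma~\ref{lem:unip}, with $F_0=\iota(k)$, to the distribution of $[A(u,\cdot)]$. It shows that $A(u,x)$ commutes with all these $E_{ij}$, or with all their transposes. Since $n\geq3$, this forces $A(u,x)$ to be scalar.

The elements $se_l$ generate $V$. Hence $A(g,x)=c(g,x)\pi(g)$ for all $g\in G$, where $c$ is a cocycle with values in $\mu_n(F)$. Let $X'$ be an ergodic component of the skew product $X\times_c\mu_n(F)$. This is a finite extension of $X$ over which $c$ is a coboundary. From now on we work over $X'$, and we may assume that $A(g,x)=\pi(g)$. Thus
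\begin{equation}\label{eq:b}
b(gg',x)=b(g,g'x)+\pi(g)b(g',x).
\end{equation}
Conjugating $\alpha$ by a map $f:X'\to F^n$ replaces $b(g,x)$ by $b(g,x)+\pi(g)f(x)-f(gx)$.

\textbf{Step 3: the translation part on $T$.}
Let $b_i$ be the $i$-th coordinate of $b$. For $t\in T$, let $\chi_i(t)$ be the $i$-th diagonal entry of $\pi(t)$. Choose $r\in k^\times$ with $|\iota(r)|\neq1$. Let $a_i\in T$ have $i$-th entry $r^{1-n}$ and all other entries equal to $r$. Then $a_i$ commutes with $H_i$, and $|\chi_j(a_i)|\neq1$ for all $j$. Replacing $r$ by $r^{-1}$ if necessary, we assume that $|\chi_i(a_i)|<1$.

Fix $i$, and write $a=a_i$ and $\kappa=\chi_i(a)$. By \eqref{eq:b}, the restriction of $b_i$ to $H_i$ is a cocycle with values in the additive group of $F$. The group $H_i$ has property (T) and is ergodic on $X'$. By Theorem~\ref{thm:T}, after conjugating by a map $X'\to Fe_i$, this restriction takes values in a compact subgroup $C<F$. For $h\in H_i$, the relation $ah=ha$ yields
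\[
b_i(a,hx)-b_i(a,x)=b_i(h,ax)-\kappa\, b_i(h,x)\in C+\kappa C.
\]
By ergodicity of $H_i$, the function $b_i(a,\cdot)$ is constant modulo the compact group $C+\kappa C$. In particular it is essentially bounded. Therefore the series
\[
f(x)=\sum_{m\geq0}\kappa^m\,b_i(a,a^{-m-1}x)
\]
converges, and $f(ax)-\kappa f(x)=b_i(a,x)$. After conjugating by $fe_i$, we have $b_i(a,\cdot)=0$. For $t\in T$, the relation $at=ta$ now gives $b_i(t,ax)=\kappa\,b_i(t,x)$. Since $a$ preserves the measure and $|\kappa|\neq1$, this implies $b_i(t,\cdot)=0$.

The conjugations just made do not change $b_j(t,\cdot)$ for $t\in T$ and $j\neq i$. So we can treat $i=1,\dots,n$ in turn, and assume that $b$ vanishes on $T$.

\textbf{Step 4: the cocycle is a homomorphism.}
If $g\in G$ commutes with $t\in T$, then \eqref{eq:b} gives $b(g,tx)=\pi(t)b(g,x)$. As above, $b_i(g,\cdot)=0$ whenever $|\chi_i(t)|\neq1$. An elementary matrix $1+sE_{jl}$ commutes with $a_m$ for $m\notin\{j,l\}$, so $b$ vanishes on it. Elementary matrices generate $H$. Hence $b$ vanishes on $H$.

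Next let $u=se_j$ with $s\in k$. It commutes with $H_j$, so $b(u,hx)=\pi(h)b(u,x)$ for $h\in H_j$. Taking $h\in T\cap H_j$ shows that $b_i(u,\cdot)=0$ for $i\neq j$. Moreover $b_j(u,\cdot)$ is $H_j$-invariant, hence constant.

It follows that $\alpha(g,x)=\rho(g)$ does not depend on $x$. The map $\rho:G\to G(F)$ is a measurable homomorphism, so it is continuous. It equals $\pi$ on $H$, and it sends $se_j$ to a translation $\eta_j(s)e_j$. Conjugation by signed permutation matrices shows that $\eta=\eta_j$ is independent of $j$. Conjugation by $T$ shows that
\[
\eta(ts)=\iota(t)^{\pm1}\eta(s)\qquad(t\in k^\times,\ s\in k),
\]
where the sign is $+$ in the first case of \eqref{eq:pi} and $-$ in the second. In the second case, $2\eta(s)=\eta(2s)=\eta(s)/2$, so $\eta=0$. In the first case, $\eta(s)=\eta(1)\iota(s)$, because $k^\times$ is dense in $k$.

\textbf{Step 5: conclusion.}
Let $F$ be an extension of $\Q_\ell$. The $\Q_\ell$-subspace $W=\eta(k)^n\subset F^n$ is invariant under the affine action of $\rho(G)$. By cofiniteness, the space of affine $\Q_\ell$-subspaces of $F^n$ of dimension $\dim W$ carries a translation invariant probability measure. If $w\in F^n$ is not parallel to such a subspace $W'$, then the distance from $0$ to $W'+tw$ tends to infinity as $t\to\infty$ in $\Q_\ell$. But the distribution of this distance does not depend on $t$. So almost every $W'$ is parallel to each vector of a $\Q_\ell$-basis of $F^n$, and $W=F^n$.

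Thus we are in the first case of \eqref{eq:pi}, $\eta(1)\neq0$, and $\iota$ is onto. The homomorphism $\rho$ is conjugate to $g\mapsto\iota(g)$ by the homothety with ratio $\eta(1)$. This proves \eqref{eq:untwist} for the original cocycle, with a map $\phi$ defined on $X'$.

Finally, consider $\psi(x',x'')=\phi(x')^{-1}\phi(x'')$ on the fiber product $X'\times_XX'$. It satisfies $\psi(gx',gx'')=\iota(g)\psi(x',x'')\iota(g)^{-1}$. Since $\iota(G)=G(F)$, Lemma~\ref{lem:density}(1) shows that $\psi$ is trivial. Hence $\phi$ factors through $X$.
\end{proof}

We now apply this to couplings.

\begin{proposition}\label{prop:taut}
Let $k,k'\in\cK$.
\begin{enumerate}[nolistsep]
\item If $G(k)\sim G(k')$, then $k\cong k'$.
\item For every $(G,G)$-coupling $\Omega$, where $G=G(k)$, there is a measurable map $\Phi:\Omega\to\hat G$ with $\Phi((g_1,g_2)\omega)=g_1\Phi(\omega)g_2^{-1}$.
\end{enumerate}
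\end{proposition}
\begin{proof}
(1) Take an ergodic coupling, with cocycle $\alpha:G(k)\times X\to G(k')$. Apply Proposition~\ref{prop:cocycle} to its projection to each factor $G(k'_w)$. We obtain a homomorphism $\iota=(\iota_w)_w:k\to k'$ and a map $\phi=(\phi_w)_w:X\to\AGL_n(k')$ which satisfy \eqref{eq:untwist}. Each $\iota_w$ is the projection to some factor of $k$, followed by an isomorphism onto $k'_w$.

Suppose that two different indices $w$ and $w'$ use the same factor of $k$. Then $\iota_{w'}=\tau\iota_w$ for an isomorphism $\tau:k'_w\to k'_{w'}$. Let $Z$ be the space of $\tau$-semilinear affine bijections $(k'_w)^n\to(k'_{w'})^n$, with the action $g\cdot z=g_{w'}zg_w^{-1}$ of $G(k')$. The map $x\mapsto\phi_{w'}(x)\,\tau\,\phi_w(x)^{-1}\in Z$ is $\alpha$-equivariant. However, the translations in $G(k'_{w'})$ act properly on $Z$, so $Z$ has no invariant probability measure. This contradicts cofiniteness.

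Hence $\iota$ is onto, and $k'$ has at most as many factors as $k$. By symmetry the two numbers agree, and $\iota$ is an isomorphism.

(2) First assume that $\Omega$ is ergodic. Identify it with $G\times X$ in such a way that the first copy of $G$ acts by left translation and the second acts as in \eqref{eq:coupling}. The proof of (1) gives $\iota\in\Aut(k)\subset\hat G$ and $\phi$ satisfying \eqref{eq:untwist}. Since $\iota g\iota^{-1}=\iota(g)$ in $\hat G$, the map $\Phi(h,x)=h\,\phi(x)\,\iota$ is equivariant as required. In general, we apply this to the ergodic components of $\Omega$. Equivariant maps on the ergodic components can be chosen so as to form a measurable map on the whole space, by \cite[Section~5]{FMW04}.
\end{proof}

The deduction of the next theorem from Proposition~\ref{prop:taut}(2) follows \cite{Fu99} and \cite[Section~2]{BFS13}. We give the argument in the form we need.

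\begin{theorem}\label{thm:rigidity}
Let $\Gamma<G=G(k)$ be a lattice, and let $\Lambda$ be a countable group with $\Lambda\sim\Gamma$. Then there are a finite index subgroup $\Lambda^0<\Lambda$ and a homomorphism $\rho:\Lambda^0\to G$ whose kernel is finite and whose image is a lattice.
\end{theorem}
\begin{proof}
Let $(\Sigma,m)\cong G\times Y$ be an ergodic $(G,\Lambda)$-coupling. Then $(\Sigma\times\Sigma)/\Lambda$ is a $(G,G)$-coupling. By Proposition~\ref{prop:taut}(2), there is a map $\Phi:\Sigma\times\Sigma\to\hat G$ with
\[
\Phi(\lambda x,\lambda y)=\Phi(x,y),\qquad\Phi(g_1x,g_2y)=g_1\Phi(x,y)g_2^{-1}.
\]
The function $\Phi(x,y)\Phi(y,z)\Phi(x,z)^{-1}$ on $\Sigma^3$ descends to $(\Sigma\times Y\times Y)/\Lambda$. This space has a finite measure which is invariant under the action of $G$ on the first coordinate, and that action conjugates the function. By Lemma~\ref{lem:density}(1), the function is trivial.

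For a generic $z$, the map $\Psi=\Phi(\cdot,z)$ therefore satisfies $\Psi(gx)=g\Psi(x)$ and $\Phi(x,y)=\Psi(x)\Psi(y)^{-1}$. The $\Lambda$-invariance of $\Phi$ shows that $\rho(\lambda)=\Psi(\lambda x)^{-1}\Psi(x)$ does not depend on $x$. So $\rho:\Lambda\to\hat G$ is a homomorphism, and
\[
\Psi(g\lambda x)=g\,\Psi(x)\,\rho(\lambda)^{-1}.
\]

The lattice $\Gamma$ has property (T), and hence so does $\Lambda$ \cite[Corollary~1.4]{Fu99}. The image of $\Lambda$ in the virtually abelian group $\hat G/G$ is thus finite, and $\Lambda^0=\rho^{-1}(G)$ has finite index. By ergodicity, $\Psi$ takes values in finitely many cosets of $G$. After translating $\Psi$ on the right and conjugating $\rho$, we may assume that $\Sigma^0=\Psi^{-1}(G)$ has positive measure. This set is a $(G,\Lambda^0)$-coupling, and $\Psi_*(m|_{\Sigma^0})$ is a Haar measure $m_G$ on $G$.

Let $B\subset G$ be a compact neighborhood of the identity, and put $E=\Psi^{-1}(B)$. Since $\Lambda^0$ acts with a fundamental domain and $m(E)<\infty$, we have
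\[
m_G(B\rho(\lambda)^{-1}\cap B)=m(\lambda E\cap E)\to0\quad\text{as }\lambda\to\infty\text{ in }\Lambda^0.
\]
So $\rho|_{\Lambda^0}$ has finite kernel and discrete image. Now let $D\subset\Sigma^0$ be a fundamental domain for $\Lambda^0$. The density $f$ of $\Psi_*(m|_D)$ is integrable, and $\sum_{\lambda\in\Lambda^0}f(g\rho(\lambda))=1$ for almost every $g$. Hence $\rho(\Lambda^0)$ has finite covolume.
\end{proof}

\section{Lattices and product decompositions}\label{sec:products}

We first determine when $G(k)$ has a lattice. The necessity of the condition comes from the classical Zassenhaus--Auslander argument (see \cite[Chapter~VIII]{Ra72}), adapted to the presence of $p$-adic factors.

\begin{proposition}\label{prop:lattice}
The group $G(k)$ contains a lattice if and only if $k$ is balanced. In that case, it contains a lattice $\cO_S^n\rtimes\SL_n(\cO_S)$, where $\cO_S$ is a ring of $S$-integers in a number field.
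\end{proposition}
\begin{proof}
Suppose that $k$ is balanced, and let $d=d_\infty(k)$. For each $\ell$ with $k_\ell\neq0$, choose a monic separable polynomial $f_\ell$ of degree $d$ with
\[
\Q_\ell[t]/(f_\ell)\cong k_\ell\times\Q_\ell^{\,d-d_\ell(k)}.
\]
For one further prime $q$, choose a monic irreducible $f_q\in\Q_q[t]$ of degree $d$. By weak approximation and Krasner's lemma, there is a monic $f\in\Q[t]$ of degree $d$ which defines the same algebras as these polynomials over the respective fields. Then $K=\Q[t]/(f)$ is a number field, and $k\cong\prod_{v\in S}K_v$ for a finite set of places $S$ containing all the archimedean ones. The ring $\cO_S$ is a cocompact lattice in $k$, and $\SL_n(\cO_S)$ is a lattice in $\SL_n(k)$ \cite[Section~I.3.2]{Ma91}. So $\cO_S^n\rtimes\SL_n(\cO_S)$ is a lattice in $G(k)$.

Conversely, let $\Delta<G=G(k)$ be a lattice. Let $L$ be the closure of its projection to $H$.

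\textbf{Claim.} The group $L$ is discrete.

\textit{Proof of the Claim.} Write $G=G_\infty\times G_f$, where $G_\infty=G(k_\infty)$ may be trivial. By \cite[Theorem~8.16]{Ra72}, there is an open neighborhood $O$ of the identity in $G_\infty$ such that every discrete subgroup generated by elements of $O$ is nilpotent of class at most $\dim G_\infty$. Let $C<G_f$ be a torsion-free compact open subgroup, and put $U=H\cap(O\times C)$.

Let $E\subset\Delta$ be a finite set whose elements have linear parts in $U$. For $s\in k^\times$ close to $0$, the automorphism $(u,h)\mapsto(su,h)$ of $G$ maps $E$ into $O\times C$. The image of $\langle E\rangle$ is then a discrete subgroup of $G_\infty\times C$. It projects injectively onto a discrete subgroup of $G_\infty$ generated by elements of $O$. So $\langle E\rangle$ is nilpotent of class at most $\dim G_\infty$. As $E$ was arbitrary, $L\cap U$ generates a nilpotent group.

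Consequently, for each $\ell$, the $\Q_\ell$-Lie algebra of $L\cap\SL_n(k_\ell)$ is nilpotent. It is normalized by $\Delta$, so by Lemma~\ref{lem:density}(2) it is an ideal of the semisimple Lie algebra $\mathfrak{sl}_n(k_\ell)$. Hence it is zero, and $L\cap\SL_n(k_\ell)$ is discrete.

The identity component of $L$ lies in $\SL_n(k_\infty)$, so $L$ is totally disconnected. A sufficiently small compact open subgroup $L_0<L$ has trivial projection to $\SL_n(k_\infty)$, and pro-$p$ projection to $\SL_n(k_p)$ for every prime $p$. Such a group is the product of its intersections with the groups $\SL_n(k_p)$, and these intersections are finite. So $L_0$ is finite, which proves the Claim.

By the Claim, $V\Delta=V\rtimes L$ is closed, and $V$ is open in it. The group $\Delta$ is a lattice in $V\Delta$ \cite[Lemma~1.6]{Ra72}. Hence $D=\Delta\cap V$ is a lattice in $V$, and it is cocompact because $V$ is abelian. In particular, its projection to $k_p^n$ spans this space over $\Q_p$. This gives
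\[
n\,d_p(k)\leq\dim_\Q(D\otimes\Q).
\]
Let $C_0$ be a compact open subgroup of $\prod_pk_p^n$, and put $D_0=D\cap(k_\infty^n\times C_0)$. The quotient $D/D_0$ is a torsion group, and $D_0$ projects injectively onto a discrete subgroup of $k_\infty^n$. Therefore $\dim_\Q(D\otimes\Q)\leq n\,d_\infty(k)$, and $k$ is balanced.
\end{proof}

\begin{lemma}\label{lem:split}
Let $\Delta<G(k)$ be a lattice which is generated by pairwise commuting nontrivial subgroups $\Delta_1,\dots,\Delta_r$. Then the factors of $k$ can be grouped as $k=k^{(1)}\times\dots\times k^{(r)}$, with $k^{(i)}\in\cK$, so that $\Delta_i$ is a lattice in $G(k^{(i)})$.
\end{lemma}
\begin{proof}
Fix a factor $k_v$. The subgroup $k_v^n$ is its own centralizer in $G(k_v)$, and $\SL_n(k_v)$ is transitive on its nonzero elements. Hence every nontrivial normal subgroup of $G(k_v)$ contains $k_v^n$.

Let $D_i$ be the Zariski closure of the projection of $\Delta_i$ to $G(k_v)$. These groups commute pairwise, and they are normal by Lemma~\ref{lem:density}(2). If two of them were nontrivial, then every $D_i$ would centralize $k_v^n$, and so would be contained in it. This contradicts Lemma~\ref{lem:density}(2). For the same reason, they are not all trivial. So exactly one $\Delta_i$ projects nontrivially to $G(k_v)$.

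Let $k^{(i)}$ be the product of the $k_v$ for which this group is $\Delta_i$. Then $\Delta_i<G(k^{(i)})$, so $k^{(i)}\neq0$, and $G(k)/\Delta=\prod_iG(k^{(i)})/\Delta_i$. Hence each $\Delta_i$ is a lattice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:decomp}]
Parts (1) and (2) follow from Propositions~\ref{prop:lattice} and \ref{prop:taut}(1). In part (3), the ``if'' direction holds because $G(k)\cong\prod_iG(k^{(i)})$.

Suppose that $\Gamma\sim\Lambda=\Lambda_1\times\dots\times\Lambda_r$, and take $\rho:\Lambda^0\to G(k)$ as in Theorem~\ref{thm:rigidity}. The product of the groups $\Lambda^0\cap\Lambda_i$ has finite index in $\Lambda^0$. So the infinite, pairwise commuting groups $\Delta_i=\rho(\Lambda^0\cap\Lambda_i)$ generate a lattice. By Lemma~\ref{lem:split}, we have $k=\prod_ik^{(i)}$, with $\Delta_i$ a lattice in $G(k^{(i)})$. Each $k^{(i)}$ is balanced by part (1). Since $\rho$ has finite kernel, $\Lambda_i\sim\Delta_i\sim G(k^{(i)})$.

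Part (3) with $r=2$, together with part (1), shows that a lattice in $G(k)$ is prime exactly when $k$ is minimal. Hence, in the situation of part (3), $\Lambda_i$ is prime exactly when $k^{(i)}$ is minimal. By part (2), the measure equivalence class of $\Lambda_i$ and the isomorphism class of $k^{(i)}$ determine each other. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:example}]
The group $\Gamma_m$ is a lattice in $G(k(m))$, where $k(m)=\R\times\prod_{p\mid m}\Q_p$. This ring is balanced. It is minimal because it has only one archimedean factor. The rings $k(m)$ are pairwise non-isomorphic, and
\[
k(m)\times k(m')\cong k(\gcd(m,m'))\times k(\operatorname{lcm}(m,m')).
\]
All assertions now follow from Theorem~\ref{mthm:decomp}.
\end{proof}

For the last proof, recall that a \textit{zero-sum sequence} is a nonempty finite family of integers with sum zero. It is \textit{minimal} if no proper nonempty subfamily has sum zero. Its \textit{set of lengths} consists of all $r$ for which it can be partitioned into $r$ minimal zero-sum sequences. We use the following case of Kainrath's theorem.

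\begin{theorem}[\cite{Ka99}]\label{thm:Kainrath}
Every nonempty finite subset of $\{2,3,\dots\}$ is the set of lengths of a zero-sum sequence of integers.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{mthm:lengths}]
Let $(a_1,\dots,a_s)$ be a zero-sum sequence with set of lengths $L$. We may assume that no $a_i$ is zero. Indeed, a term $0$ can be replaced by two terms $N$ and $-N$, where $N$ exceeds the sum of the absolute values of all other terms. A zero-sum subfamily then contains both of the new terms or neither, so the set of lengths does not change.

Let $F_{p,a}$ be the unramified extension of $\Q_p$ of degree $a$. Put $d=\sum_{a_i>0}a_i$ and
\[
k=\R^d\times\prod_{a_i>0}F_{2,a_i}\times\prod_{a_i<0}F_{3,-a_i}.
\]
Then $d_2(k)=d_3(k)=d_\infty(k)=d$, so $k$ is balanced. By Proposition~\ref{prop:lattice}, $G(k)$ contains a lattice $\Gamma=\cO_S^n\rtimes\SL_n(\cO_S)$. This group embeds into $\SL_{n+1}(\C)$ and has property (T).

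Suppose that $k=k^{(1)}\times\dots\times k^{(r)}$ with all $k^{(j)}$ balanced. For $p=2,3$, the inequalities $d_p(k^{(j)})\leq d_\infty(k^{(j)})$ add up to an equality, so each of them is an equality. Hence the $2$-adic and $3$-adic factors of each $k^{(j)}$ are indexed by a nonempty zero-sum subfamily of $(a_i)_i$. Conversely, every partition of $(a_i)_i$ into zero-sum subfamilies arises in this way, by giving each part as many copies of $\R$ as the sum of its positive terms.

The same argument applied to $k^{(j)}$ shows that this ring is minimal if and only if the corresponding subfamily is minimal. So $k$ is a product of $r$ minimal balanced rings if and only if $r\in L$. Theorem~\ref{mthm:decomp} completes the proof.
\end{proof}

\begin{thebibliography}{FMW04}

\bibitem[BFS13]{BFS13} U. Bader, A. Furman, and R. Sauer, \emph{Integrable measure equivalence and rigidity of hyperbolic lattices}, Invent. Math. \textbf{194} (2013), 313--379.

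\bibitem[BHV08]{BHV08} B. Bekka, P. de la Harpe, and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem[DD25]{DD25} C. Ding and D. Drimbe, \emph{Relative solidity for biexact groups in measure equivalence}, arXiv:2503.24167.

\bibitem[Dr22]{Dr22} D. Drimbe, \emph{Measure equivalence rigidity via s-malleable deformations}, arXiv:2209.13320.

\bibitem[DHI16]{DHI16} D. Drimbe, D. Hoff, and A. Ioana, \emph{Prime II$_1$ factors arising from irreducible lattices in products of rank one simple Lie groups}, J. Reine Angew. Math. \textbf{757} (2019), 197--246.

\bibitem[FM03]{FM03} D. Fisher and G. A. Margulis, \emph{Local rigidity for cocycles}, Surveys in Differential Geometry VIII, International Press, 2003, 191--234; arXiv:math/0303236.

\bibitem[FMW04]{FMW04} D. Fisher, D. Witte Morris, and K. Whyte, \emph{Nonergodic actions, cocycles and superrigidity}, New York J. Math. \textbf{10} (2004), 249--269.

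\bibitem[Fu99]{Fu99} A. Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. \textbf{150} (1999), 1059--1081.

\bibitem[Gr93]{Gr93} M. Gromov, \emph{Asymptotic invariants of infinite groups}, Geometric group theory, Vol.~2, Cambridge University Press, 1993.

\bibitem[ITD25]{ITD25} A. Ioana and R. Tucker-Drob, \emph{A continuum of non-measure equivalent groups}, arXiv:2512.04531.

\bibitem[Ka99]{Ka99} F. Kainrath, \emph{Factorization in Krull monoids with infinite class group}, Colloq. Math. \textbf{80} (1999), 23--30.

\bibitem[Ma91]{Ma91} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[MS06]{MS06} N. Monod and Y. Shalom, \emph{Orbit equivalence rigidity and bounded cohomology}, Ann. of Math. \textbf{164} (2006), 825--878.

\bibitem[Ra72]{Ra72} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

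\bibitem[Sa09]{Sa09} H. Sako, \emph{Measure equivalence rigidity and bi-exactness of groups}, J. Funct. Anal. \textbf{257} (2009), 3167--3202.

\bibitem[Wi96]{Wi96} D. Witte, \emph{Cocycle superrigidity for ergodic actions of non-semisimple Lie groups}, arXiv:math/9607219.

\bibitem[Zi84]{Zi84} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
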